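# Freiman's theorem with optimal bounds for coset progressions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a finite subset of an abelian group with $|A+A|\le K|A|$, where $K\ge3$. We prove that $A$ is covered by $K^{O(1)}$ translates of a coset progression of rank $O(\log K)$ and volume $K^{O(\log\log K)}|A|$. None of these three bounds can be improved while keeping the other two. We obtain Marton's conjecture in exponent $q$ with the optimal bound $K^{O(\log q)}$, and an inverse theorem for the Ruzsa divergence. The main step finds a subset of density $K^{-O(1)}$ with polynomial growth of order $O(\log K)$ at every scale.

## 1. Introduction

Madiman and Kontoyiannis [MK] organise the entropy theory of sums around the *Ruzsa divergence*
$$d_R(X\|Y)=\mathbf H(X-Y)-\mathbf H(X),$$
computed for independent $X,Y$. They prove Freiman-type inverse results for it under log-concavity. The general inverse problem, to describe the variables with small $d_R(X\|X)$, is the entropy form of Freiman's problem on sets of small doubling.

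Throughout, $G$ is an abelian group and $A\subseteq G$ is finite and nonempty, with
$$|A+A|\le K|A|,\qquad K\ge3.$$
All implied constants are absolute, and $mB$ is the $m$-fold sumset of $B$. A *coset progression* is a set
$$P=H+\{x_0+a_1x_1+\dots+a_rx_r:\ a_i\in\mathbb Z,\ 0\le a_i<N_i\},$$
where $H$ is a finite subgroup. Its *rank* is $r$ and its *volume* is $|H|N_1\cdots N_r\ge|P|$. We do not require it to be proper. A *convex* coset progression is defined with a symmetric convex body in place of the box.

### Previous results

The theorem of Freiman, extended to all abelian groups by Green and Ruzsa [GR], covers $A$ by $O_K(1)$ translates of a coset progression of rank $O_K(1)$ and size $O_K(|A|)$. The polynomial Freiman–Ruzsa conjecture asks for $K^{O(1)}$ translates of a convex coset progression of rank $O(\log K)$ and size $K^{O(1)}|A|$. The best known results are as follows.

* **General groups.** Raghavan [Ra], with an improvement by Yip, obtained $K^{O(\log\log K)}$ translates of a convex coset progression of rank $O(\log K\log\log K)$ and size $K^{O(\log\log K)}|A|$. This improved the bounds of Sanders and Konyagin [Sa].
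* **Groups of exponent $q$.** Gowers, Green, Manners and Tao [GGMT1, GGMT2] proved Marton's conjecture, with $K^{O(q^3)}$ cosets of a subgroup of size at most $|A|$.
* **The group $\mathbb Z^D$.** The set $A$ is covered by $K^{O(1)}$ cosets of a subgroup of rank $O(\log K)$ [GMT, GGMT1]. This "weak" theorem gives no bound on size.
* **Lower bound.** Lovett and Regev [LR] showed that polynomial bounds fail for ordinary progressions.

### New results

**Theorem 1.** The set $A$ is covered by $K^{O(1)}$ translates of a coset progression of rank $O(\log K)$ and volume at most $K^{O(\log\log K)}|A|$, whose subgroup satisfies $|H|\le|A|$.

Section 8 shows that the three bounds are optimal for coset progressions. The number of translates and the rank are those predicted by the polynomial Freiman–Ruzsa conjecture. We do not prove its remaining prediction, that a convex progression can achieve size $K^{O(1)}|A|$ at the same time.

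**Theorem 2.** There is $A'\subseteq A$ with $|A'|\ge K^{-O(1)}|A|$ and
$$|m(A'-A')|\le m^{O(\log K)}|A'|\qquad\text{for all }m\ge2.$$

**Corollary 3.** If $qG=0$, where $q\ge2$, then $A$ is covered by $K^{O(1)}$ cosets of a subgroup of size at most $K^{O(\log q)}|A|$. It is also covered by $K^{O(\log q)}$ cosets of a subgroup of size at most $|A|$.

For example, over $\mathbb F_p$ we need only $K^{O(1)}$ translates of a subspace of dimension $\log_p|A|+O(\log K)$, with constants independent of $p$.

**Corollary 4.** Let $X$ be a finitely supported $G$-valued random variable with $d_R(X\|X)\le k$, where $k\ge2$. There is a coset progression $P$ of rank $O(k)$ whose uniform distribution $U_P$ satisfies
$$d_R(U_P\|X)=O(k),\qquad d_R(X\|U_P)=O(k\log k).$$

### Method

Minimising an entropy functional, as in [GGMT1], costs a factor $K^{O(1/\eta)}$. It yields a variable whose entropic doubling grows by a factor of at most $1+\eta$ under each self-convolution. This is essentially Raghavan's mechanism, and it leads him to take $\eta\approx1/\log\log K$. We keep $\eta$ constant by means of two new ingredients.

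First, minimality gives an information inequality that passes to *every* integer linear combination of independent copies, with no loss in $\eta$. Second, for any variable satisfying this inequality, either the doubling decays under convolution or dilates grow faster than sums.

We apply this dichotomy to a long base-two expansion $\sum_{i\le J}2^i\cdot X_i$, which dilation by $2$ barely changes. Its doubling must therefore decay, and this gives polynomial growth.

The near-independence estimate in Lemma 9 and the use of the Balog–Szemerédi–Gowers lemma are adapted from [GGMT1, GGMT2], but we do not use their main theorems. Section 7 refines an argument of Sanders [Sa].

We use two standard facts [TV]. The Plünnecke–Ruzsa inequality states that $|aA-bA|\le K^{a+b}|A|$. Ruzsa's covering lemma states that $A$ is covered by at most $|A+A'|/|A'|$ translates of $A'-A'$.

## 2. Entropy preliminaries

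All random variables take finitely many values. We write $Z^{*m}$ for a sum of $m$ independent copies of $Z$, and $a\cdot Z$ for the dilate. We call $Z$ *symmetric* if $-Z$ has the same law. For independent copies of $N$ and $Y$, put
$$\rho(N\|Y)=\mathbf H(N+Y)-\mathbf H(N)=\mathbf I(Y;N+Y)=d_R(N\|-Y)\ge0.$$

**Lemma 5.**

(a) For a homomorphism $\pi$, we have $\rho(\pi N\|\pi Y)\le\rho(N\|Y)$.

(b) If $N_1,\dots,N_l$ are independent and $Y_1,\dots,Y_l$ have any joint law, then
$$\rho\Big(\sum N_i\,\Big\|\,\sum Y_i\Big)\le\sum\rho(N_i\|Y_i).$$
In particular, $\rho(N_1+N_2\|Y)\le\rho(N_1\|Y)$.

*Proof.* Part (a) is data processing. For (b), take $(N_i)$ independent of $(Y_i)$. Data processing bounds the left side by
$$\mathbf I\big((Y_i)_i;(N_i+Y_i)_i\big)=\mathbf H\big((N_i+Y_i)_i\big)-\sum\mathbf H(N_i).$$
Now use subadditivity of entropy. ∎

It follows that $m\mapsto\mathbf H(Z^{*m})$ is nondecreasing and concave.

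The next lemma is a form of Tao's entropic Balog–Szemerédi–Gowers lemma, with the proof from [GGMT1].

**Lemma 6.** Let $X,Y$ be $G$-valued, let $S$ be any random variable, and put $W=(S,X+Y)$. Let $(X_1,Y_1)$ and $(X_2,Y_2)$ be conditionally independent copies of $(X,Y)$ given $W$. Then
$$\mathbf H(X_1-Y_2\mid W)\le\mathbf H(X+Y\mid S)+2\mathbf I(X;Y\mid S).$$

*Proof.* By averaging, we may assume that $S$ is constant. Put $R=X_1-Y_2=X_2-Y_1$. Submodularity gives
$$\mathbf H(R)+\mathbf H(R,X_1,Y_1)\le\mathbf H(R,X_1)+\mathbf H(R,Y_1).$$
The right side equals $\mathbf H(X_1,Y_2)+\mathbf H(X_2,Y_1)$, which is at most $2\mathbf H(X)+2\mathbf H(Y)$. Also $\mathbf H(R,X_1,Y_1)=2\mathbf H(X,Y)-\mathbf H(X+Y)$. Rearrange and use $\mathbf H(R\mid W)\le\mathbf H(R)$. ∎

## 3. Stable random variables

Fix the following absolute constants, which we have not tried to optimise:
$$s=256,\qquad n=2^s,\qquad L=3n,\qquad c=\frac1{100n},\qquad\eta=\frac c{2L}.$$
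Note that $(1+\eta)^L\le1+c$.

Call a pair of laws $(X,Y)$ on a group *stable* if
$$\mathbf I(X+Y;U,V)\le\frac{1+\eta}2\big(\mathbf I(X;U)+\mathbf I(Y;V)\big)\tag{1}$$
for all auxiliary variables $U,V$ such that $(X,U)$ is independent of $(Y,V)$. Call $Z$ *stable* if $(Z,Z)$ is stable. This is a strong data processing inequality, and it tensorises by the usual chain-rule argument.

**Lemma 7.** Products of stable pairs are stable, and so are homomorphic images of stable pairs. In particular, every integer linear combination of independent copies of a stable variable is stable.

*Proof.* Let $(X_1,Y_1)$ and $(X_2,Y_2)$ be stable. Take the four variables independent, with $(X_1,X_2,U)$ independent of $(Y_1,Y_2,V)$. The chain rule gives
$$\mathbf I(X_1+Y_1,X_2+Y_2;U,V)\le\mathbf I(X_1+Y_1;U,V)+\mathbf I\big(X_2+Y_2;(U,X_1),(V,Y_1)\big).$$
Apply (1) to both terms. Then use
$$\mathbf I(X_1;U)+\mathbf I(X_2;U,X_1)=\mathbf I(X_1,X_2;U)$$
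and the corresponding identity for $Y_1,Y_2,V$. This proves the claim for products.

Now let $(X,Y)$ be stable and let $\pi$ be a homomorphism. Given a joint law of $(\pi X,U)$, extend it so that $X$ and $U$ are conditionally independent given $\pi X$. Then $\mathbf I(X;U)=\mathbf I(\pi X;U)$. Do the same for $Y$ and $V$, and apply (1) and data processing. ∎

**Lemma 8.** There are independent $A$-valued variables $X,Y$ such that $X+Y$ is stable and
$$\mathbf H(X)\ge\log|A|-\eta^{-1}\log K.$$

*Proof.* By compactness, choose independent $A$-valued $X,Y$ minimising
$$\Psi(X,Y)=\mathbf H(X+Y)-\tfrac{1+\eta}2\big(\mathbf H(X)+\mathbf H(Y)\big).$$
Comparison with two uniform variables gives
$$-\tfrac\eta2\big(\mathbf H(X)+\mathbf H(Y)\big)\le\Psi(X,Y)\le\log K-\eta\log|A|.$$
This gives the entropy bound, after exchanging $X$ and $Y$ if necessary.

Conditional laws are still supported on $A$. Averaging the inequality
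$$\Psi\big((X\mid U=u),(Y\mid V=v)\big)\ge\Psi(X,Y)$$
over $u,v$ gives (1). So $(X,Y)$ and $(Y,X)$ are stable pairs. Take their product and apply the addition map $G^2\to G$. By Lemma 7, $X+Y$ is stable. ∎

For a stable variable $Z$, write
$$h(m)=\mathbf H(Z^{*m}),\qquad D_j=h(2^{j+1})-h(2^j).$$

**Lemma 9.** Consider a $2\times2^j$ array of independent copies of a stable $Z$. Let $U$ be the sum of the first row, $\mathbf C$ the vector of column sums, and $S$ the total sum. Then
$$\mathbf I(U;\mathbf C\mid S)\le D_0-D_j+\eta\big(h(2^j)-h(1)\big).$$

*Proof.* Let $\mathbf Z,\mathbf Z'$ be the two rows with their last entries removed. By Lemma 7,
$$\mathbf I(\mathbf Z+\mathbf Z';U,S-U)\le(1+\eta)\mathbf I(\mathbf Z;U)=(1+\eta)\big(h(2^j)-h(1)\big).$$
Given $S$, the vectors $\mathbf Z+\mathbf Z'$ and $\mathbf C$ determine each other. So the left side equals
$$\mathbf I(\mathbf Z+\mathbf Z';S)+\mathbf I(\mathbf C;U\mid S)=h(2^{j+1})-h(2)+\mathbf I(\mathbf C;U\mid S).\qquad∎$$

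Taking $j=1$ gives $D_1\le(1+\eta)D_0$. Every $Z^{*2^j}$ is stable, so
$$D_{j+1}\le(1+\eta)D_j\qquad(j\ge0).\tag{2}$$

## 4. Either doubling decays or dilates outgrow sums

**Proposition 10.** Let $Z$ be symmetric and stable, and let $N_0,\dots,N_s$ be independent copies of $Z^{*2^{n+8}}$. Then either $D_L\le(1-c)D_0$, or
$$D_L\le\mathbf H\Big(\sum_{b=0}^s2^b\cdot N_b\Big)-h(2^{n+17}).$$

*Proof.* Put $D=D_0$ and suppose that $D_L>(1-c)D$. By (2), we have $D>0$ and
$$(1-2c)D\le D_j\le2D\qquad(0\le j\le L).\tag{3}$$
Concavity of $h$ then gives
$$h(t+1)-h(t)\le4D/t\qquad(t=2^j,\ 1\le j\le L).\tag{4}$$

Take independent copies $Z_\omega$ of $Z$, indexed by $\omega\in\{0,1\}^n$, and set
$$S=\sum_\omega Z_\omega,\qquad U_i=\sum_{\omega:\,\omega_i=1}Z_\omega,\qquad T_i=U_1+\dots+U_i.$$

**Step 1: the $U_i$ are almost independent given $S$.** View the cube as a $2\times2^{n-1}$ array whose columns are the edges in direction $i$. The column sums determine every $U_l$ with $l\ne i$. Lemma 9 and (3) give
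$$\mathbf I\big(U_i;(U_l)_{l\ne i}\mid S\big)\le2cD+2\eta nD\le3cD.\tag{5}$$
Moreover, $U_1$ and $S-U_1$ are independent, so
$$\mathbf H(T_1\mid S)=2h(2^{n-1})-h(2^n)\ge h(2^n)-4D.\tag{6}$$

**Step 2: the entropies of the $T_i$ grow.** We show by induction that
$$\mathbf H(T_{2i}\mid S)\ge\mathbf H(T_i\mid S)+D/4\qquad(i=1,2,4,\dots,n/2).\tag{7}$$
Put $X=T_i$ and $Y=T_{2i}-T_i$. Permuting coordinates shows that $(X,S)$ and $(Y,S)$ have the same law. Define
$$a=\mathbf H(X\mid S),\qquad\gamma=\mathbf H(X+Y\mid S)-a,\qquad\iota=\mathbf I(X;Y\mid S).$$
By (5) and the chain rule, $\iota\le3icD\le D/50$. By (6) and the earlier cases of (7), $a\ge h(2^n)-4D$. Suppose for a contradiction that $\gamma<D/4$.

Use the notation of Lemma 6. Both $\mathbf H(X\mid W)$ and $\mathbf H(Y\mid W)$ equal
$$v:=\mathbf H(X,Y\mid S)-\mathbf H(X+Y\mid S)=a-\gamma-\iota\ge h(2^n)-5D.$$
That lemma gives
$$\mathbf H(X_1-Y_2\mid W)\le v+2\gamma+3\iota.\tag{8}$$

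Let $N,N'$ be copies of $Z^{*2^L}$, independent of each other and of everything else. The variable $X$ is a sum of at most $2^{n+s}$ possibly dependent copies of $Z$. Split $N$ into $2^{n+s}$ equal blocks. Lemma 5(b) and (4) give
$$\mathbf H(N+X)-h(2^L)\le2^{n+s}\,\frac{4D}{2^{L-n-s}}\le\frac D{16}.\tag{9}$$
Together with (3), this shows that $\mathbf H(N+X)-v\le2LD$.

The variable $N$ is stable. For any further independent variables $V,V'$, apply (1) with auxiliary variables $N+V$ and $N'+V'$. This gives
$$\begin{aligned}h(2^{L+1})-\mathbf H(V+V')&\le\mathbf I(N+N';N+N'+V+V')\\&\le\tfrac{1+\eta}2\big(\mathbf H(N+V)-\mathbf H(V)+\mathbf H(N+V')-\mathbf H(V')\big).\end{aligned}$$
Take $V$ and $V'$ with the laws of $(X\mid W=w)$ and $(-Y\mid W=w)$, and average over $w$. Conditioning reduces entropy, and $-Y$ has the law of $X$ because $Z$ is symmetric. Hence
$$h(2^{L+1})-\mathbf H(X_1-Y_2\mid W)\le(1+\eta)\big(\mathbf H(N+X)-v\big).$$
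Substituting (8) and (9), we get
$$D_L\le2\gamma+3\iota+\frac D{16}+2\eta LD\le\Big(\frac12+\frac3{50}+\frac1{16}+c\Big)D<(1-c)D.$$
This contradiction proves (7). Adding its $s=256$ instances to (6) yields
$$\mathbf H(T_n)\ge h(2^n)+60D.\tag{10}$$

**Step 3: comparison with dilates.** We have $T_n=\sum_\omega|\omega|\cdot Z_\omega$, where $|\omega|=\sum_i\omega_i\le2^s$. Expanding $|\omega|$ in base two gives
$$T_n=\sum_{b=0}^s2^b\cdot R_b,$$
where each $R_b$ is a sum of at most $2^n$ independent copies of $Z$. Put $M=\sum_b2^b\cdot N_b$. By Lemma 5, concavity and (4),
$$\mathbf H(T_n)-\mathbf H(M)\le\rho(M\|T_n)\le\sum_b\rho(N_b\|R_b)\le257\cdot2^n\cdot\frac{4D}{2^{n+8}}\le5D.$$
By (3), $h(2^{n+17})\le h(2^n)+34D$. Combining these bounds with (10) gives
$$\mathbf H(M)-h(2^{n+17})\ge21D\ge D_L.\qquad∎$$

## 5. Stable variables have polynomial growth

For independent copies $X_i$ of $X$, define
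$$\kappa(X)=\mathbf H(X_0+X_1+2\cdot X_2+2\cdot X_3)-\mathbf H(X).$$
By Lemma 5(a), $\kappa$ does not increase under homomorphisms.

**Theorem 11.** Let $X$ be symmetric and stable, with $0$ in its support. Let $\kappa=\kappa(X)$, and let $G_0$ be the group generated by the support of $X$. Then:

(i) $\mathbf H(X^{*m})\le\mathbf H(X)+O(\kappa\log m)$ for all $m\ge2$.

(ii) $\log|G_0/(q\cdot G_0)|\le\mathbf H(X)+O(\kappa\log q)$ for all $q\ge2$.

*Proof.* For $j,J\ge0$, take independent copies $Y_i$ of $Y=X^{*2^j}$ and put
$$Z_{j,J}=\sum_{i=0}^J2^i\cdot Y_i,\qquad\Phi(j,J)=\mathbf H(Z_{j,J}).$$
Each $Z_{j,J}$ is symmetric, and it is stable by Lemma 7. Also $Z_{j,J}^{*2}$ has the law of $Z_{j+1,J}$.

The function $\Phi$ is nondecreasing in both variables. It is concave in $J$: since $Z_{j,J}$ has the law of an independent sum $Y+2\cdot Z_{j,J-1}$, Lemma 5 gives
$$\rho(Z_{j,J}\|2^{J+1}\cdot Y)\le\rho(2\cdot Z_{j,J-1}\|2^{J+1}\cdot Y)\le\rho(Z_{j,J-1}\|2^J\cdot Y).$$

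Fix $J\ge1$. As $\kappa=\Phi(1,1)-\Phi(0,0)$, concavity gives
$$\Phi(1,J)-\Phi(0,0)\le J\kappa.\tag{11}$$
Define the nonnegative quantities
$$\Delta_j=\Phi(j+1,J)-\Phi(j,J),\qquad E_j=\Phi(j,J)-\Phi(j,0).$$

Apply Proposition 10 to $Z=Z_{j,J}$, and write $j'=j+n+17$. The variable $\sum_b2^b\cdot N_b$ is a linear combination of independent copies of $X$, with coefficients in $\{1,2,4,\dots,2^{J+s}\}$. Each coefficient occurs at most $(s+1)2^{j+n+8}\le2^{j'}$ times. Adding independent summands cannot decrease entropy, so
$$\mathbf H\Big(\sum_b2^b\cdot N_b\Big)\le\Phi(j',J+s)\le\Phi(j',J)+\frac sJE_{j'}.$$
The last step uses concavity in $J$. In either case of Proposition 10 we therefore have
$$\Delta_{j+L}\le(1-c)\Delta_j+\frac sJE_{j+n+17}.\tag{12}$$

For $j<L$, (2) and (11) give $\Delta_j\le2J\kappa$. Let $u\ge1$ and $\Sigma=\sum_{j<u}\Delta_j$. Summing (12), and using $n+17\le L$, gives
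$$\Sigma\le2LJ\kappa+(1-c)\Sigma+\frac sJ\sum_{j<u}E_j.$$
With $C_0=3L/c$, this and (11) yield
$$\Phi(u,J)-\mathbf H(X)\le C_0J\kappa+\frac{C_0}J\sum_{j<u}E_j.\tag{13}$$

*Proof of (i).* For $j<u$ we have $E_j\le\Phi(u,J)-\mathbf H(X)$. Take $J=2C_0u$, so that the last term of (13) is at most half the left side. Then
$$\mathbf H(X^{*2^u})-\mathbf H(X)\le\Phi(u,J)-\mathbf H(X)\le4C_0^2\kappa u.$$
Monotonicity in $m$ gives (i).

*Proof of (ii).* Replace $X$ by its image in the finite group $G_0/(q\cdot G_0)$. This preserves stability and increases neither $\mathbf H(X)$ nor $\kappa$. So we may assume that $q\cdot G_0=0$.

Put $f(j)=\Phi(j,0)$ and $\tau=\log|G_0|-\mathbf H(X)$. The support of $X$ generates $G_0$ and contains $0$, so $X^{*m}$ converges to the uniform law. Thus $f(j)-f(0)$ increases to $\tau$.

Let $l$ be least with $2^l\ge q(J+1)$. Reducing the coefficients $2^i$ modulo $q$ writes $Z_{j,J}$ as a sum of at most $2^l$ possibly dependent copies of $Y$. Split $Y^{*2^{2l+1}}$ into $2^l$ equal blocks. Lemma 5(b) and concavity give
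$$\Phi(j,J)\le f(j+2l+1)+2^l\rho\big(Y^{*2^{l+1}}\|Y\big)\le f(j+2l+1)+f(j+l+1)-f(j+l).$$
Subtracting $f(j)$ and telescoping gives $\sum_{j\ge0}E_j\le(2l+2)\tau$. Letting $u\to\infty$ in (13), we obtain
$$\tau\le C_0J\kappa+\frac{C_0(2l+2)}J\,\tau.$$
Since $l=O(\log q+\log J)$, some $J=O(\log q)$ makes the last coefficient at most $1/2$. Hence $\tau=O(\kappa\log q)$. ∎

## 6. Proof of Theorem 2

Put $k=\log K$. Take $X,Y$ from Lemma 8, with independent copies $X',Y'$, and set
$$Z=X+Y-X'-Y'.$$
This variable is symmetric and stable. Its support contains $0$ and lies in $2A-2A$. By Lemma 8 and the Plünnecke–Ruzsa inequality,
$$\log|A|-k/\eta\le\mathbf H(Z)\le\log|A|+4k,\qquad\kappa(Z)\le\log|12A-12A|-\mathbf H(Z)=O(k).$$
Theorem 11(i) therefore gives
$$\mathbf H(Z^{*m})\le\mathbf H(Z)+O(k\log m)\qquad(m\ge2).\tag{14}$$

For $j\ge1$, let $N_j=Z^{*8^j}$ be independent of $X$. For $x$ in the support of $X$, define the relative entropy
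$$g_j(x)=\mathrm{KL}(x+N_j\,\|\,X+N_j).$$
By concavity and (14),
$$\mathbb E\,g_j(X)=\rho(N_j\|X)\le\rho(N_j\|Z)=O(kj8^{-j}).$$
So $\mathbb E\sum_j2^jg_j(X)\le C_1k$ for an absolute constant $C_1$. Let
$$A'=\Big\{x\in\operatorname{supp}X:\ \sum_{j\ge1}2^jg_j(x)\le2C_1k\Big\}.$$
Markov's inequality gives $\mathbb P(X\in A')\ge1/2$. Consequently
$$\mathbf H(X)\le\log2+\tfrac12\log|A'|+\tfrac12\log|A|,$$
and so $|A'|\ge\frac14K^{-2/\eta}|A|$.

Put $B=A'-A'$, $m=2^j$ and $N=N_j^{*2m}$. Let $Q$ be the law of the independent sum $(X-X')^{*m}+N$. Every $y\in mB$ is a sum of $m$ elements of $A'$ and $m$ elements of $-A'$. Relative entropy is subadditive under convolution, and $N_j$ is symmetric, so
$$\mathrm{KL}(y+N\,\|\,Q)\le2m\cdot2^{-j}\cdot2C_1k=4C_1k.$$
If $T$ is uniform on $mB$ and independent of $N$, it follows that $\mathbf I(T;T+N)\le4C_1k$. Therefore
$$\log|mB|\le\mathbf H(T+N)\le\mathbf H(N)+4C_1k\le\log|A'|+O(kj).$$
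Rounding a general $m\ge2$ up to a power of two proves Theorem 2. ∎

## 7. From polynomial growth to a progression

**Proposition 12.** Let $B=-B$ be a finite set containing $0$, with $|mB|\le m^d|B|$ for all $m\ge1$, where $d\ge2$. Then $B$ lies in a coset progression in $\langle B\rangle$ of rank $O(d)$ and volume at most $d^{O(d)}|B|$.

*Proof.* We may assume that $G=\langle B\rangle$. Increasing $d$ by a bounded factor, we may also assume that $d$ is a sufficiently large prime. Put $\varepsilon=d^{-4}$.

**A Bohr set.** Since $(1+\varepsilon)^{d^6-1}>d^{6d}$, some $t$ with $1\le t<d^6$ satisfies $|(t+1)B|\le(1+\varepsilon)|tB|$. Let $\mu$ be the uniform probability measure on $E=tB$. Its Fourier transform is real. Put
$$\Gamma=\{\chi\in\widehat G:|\widehat\mu(\chi)|\ge1/2\}.$$
Define $\phi:G\to\ell^\infty(\Gamma)$ by $\chi(x)=e^{2\pi i\phi(x)_\chi}$, with $\phi(x)_\chi\in(-\frac12,\frac12]$.

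For $b\in B$ we have $|E\triangle(E+b)|\le2\varepsilon|E|$. Hence $|1-\chi(b)|\le4\varepsilon$ for $\chi\in\Gamma$, and so $\|\phi(b)\|_\infty\le\varepsilon$.

Let $\mathcal B=\{x:\|\phi(x)\|_\infty\le1/6\}$ and $w=d^2$. For $x\in\mathcal B$ and $\chi\in\Gamma$ we have $\operatorname{Re}\chi(x)\ge1/2$. Fourier inversion and Parseval's identity give
$$\mu^{*2w}(x)\ge\frac12\int_{\widehat G}\widehat\mu^{\,2w}-\frac32\int_{\widehat G\setminus\Gamma}\widehat\mu^{\,2w}\ge\frac1{2|wE|}-\frac{3\cdot4^{1-w}}{2|E|}.$$
This is positive, because $|wE|\le d^{8d}|E|$. Thus $\mathcal B\subseteq2wE\subseteq d^9B$, and $|\mathcal B|\le d^{9d}|B|$.

**A lattice.** Let $H_0=\bigcap_{\chi\in\Gamma}\ker\chi$. This subgroup lies in $\mathcal B$, so it is finite. Let $\Lambda\cong\mathbb Z^r$ be the subgroup of $\ell^\infty(\Gamma)$ generated by $\phi(B)$.

For each $v\in\Lambda$ there is an $x\in G$, unique modulo $H_0$, with $\chi(x)=e^{2\pi iv_\chi}$ for all $\chi\in\Gamma$. This defines a homomorphism $\psi:\Lambda\to G/H_0$ with $\psi(\phi(b))=b+H_0$. It maps the vectors of norm at most $1/6$ injectively into $\mathcal B/H_0$. Hence
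$$|B|\le|H_0|\,|\phi(B)|,\qquad|H_0|\cdot\#\{v\in\Lambda:\|v\|_\infty\le1/6\}\le d^{9d}|B|.\tag{15}$$

**The rank.** Suppose that $r\ge10d$. The set $\phi(B)$ spans $\Lambda/(d\cdot\Lambda)\cong\mathbb F_d^r$, so it contains $v_1,\dots,v_{10d}$ that are independent in this quotient. The vectors
$$d\cdot v+\sum_ia_iv_i\qquad(v\in\phi(B),\ 0\le a_i<d)$$
are then distinct, and they have norm at most $(d+10d^2)\varepsilon\le1/6$. There are $d^{10d}|\phi(B)|$ of them, contradicting (15). So $r<10d$.

**The volume.** If $r=0$, take the progression $H_0$. Otherwise we use a reduced basis of the dual lattice, as in [vHK].

Identify $\Lambda$ with $\mathbb Z^r$, and choose $v_1,\dots,v_r\in\phi(B)$ maximising $\delta=|\det(v_1,\dots,v_r)|$. By Cramer's rule, $\phi(B)\subseteq\sum_i[-1,1]v_i$. The parallelepiped $\sum_i[0,1)v_i$ contains exactly $\delta$ lattice points, all of norm at most $r\varepsilon\le1/6$. So (15) gives $|H_0|\delta\le d^{9d}|B|$.

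On the dual space, the norm $\nu(\xi)=\max_i|\xi(v_i)|$ has a unit ball of volume $2^r/\delta$. By Minkowski's second theorem, the successive minima of $\Lambda^*$ satisfy $\prod\lambda_i\le\delta$. By Mahler's basis lemma [Ca], $\Lambda^*$ has a basis $\xi_1,\dots,\xi_r$ with $\nu(\xi_i)\le r\lambda_i$. Each $\nu(\xi_i)$ is a positive integer.

Let $e_1,\dots,e_r$ be the dual basis of $\Lambda$. Then
$$\phi(B)\subseteq\Big\{\sum a_ie_i:\ a_i\in\mathbb Z,\ |a_i|\le r\nu(\xi_i)\Big\},$$
and this progression has volume at most $(3r^2)^r\delta$. Apply $\psi$ and lift to $G$. We obtain a coset progression containing $B$, with subgroup $H_0$, rank $r$, and volume at most $(3r^2)^rd^{9d}|B|=d^{O(d)}|B|$. ∎

### Proof of Theorem 1

Keep $k$, $Z$, $A'$ and $B=A'-A'$ from Section 6. Since $|A+A'|\le K^{O(1)}|A'|$, Ruzsa's covering lemma covers $A$ by $K^{O(1)}$ translates of $B$.

By Theorem 2, Proposition 12 applies with $d=O(k)$. As $|B|\le K^2|A|$, it places $B$ in a coset progression of rank $O(k)$ and volume at most $K^{O(\log\log K)}|A|$. It remains to shrink the subgroup $H_0$ of this progression.

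Let $G_0$ be generated by the support of $Z$. It contains $B$, and hence $H_0$. By Theorem 11(ii), there is an integer $t=O(k)$ such that
$$|G_0/(q\cdot G_0)|\le q^t|A|\qquad\text{for all }q\ge2.\tag{16}$$
Write $G_0\cong\bigoplus_i\mathbb Z/q_i\mathbb Z$, where $q_i\ne1$ and $q_{i+1}\mid q_i$, allowing $q_i=0$. Let $H_1$ be the sum of the factors with $i>t$.

We claim that $|H_1|\le|A|$. This is clear if there are no such factors. Otherwise, (16) with large $q$ shows that $q_{t+1}\ne0$. For $q=q_{t+1}$, the left side of (16) equals $q^t|H_1|$, which proves the claim.

Put $H=H_0\cap H_1$. The finite group $H_0/H$ embeds in $G_0/H_1$, which is generated by $t$ elements. So $H_0/H$ is a direct sum of at most $t$ cyclic groups. Thus $H_0$ is itself a coset progression with subgroup $H$, rank at most $t$, and volume $|H_0|$. Substituting this description keeps the volume unchanged and raises the rank by $O(k)$. ∎

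## 8. Corollaries and optimality

**Proof of Corollary 3.** Take the progression from Theorem 1. The subgroup $H'=H+\langle x_1,\dots,x_r\rangle$ satisfies $[H':H]\le q^r=K^{O(\log q)}$, and $K^{O(1)}$ cosets of $H'$ cover $A$. Since $|H|\le|A|$, both statements follow. ∎

**Proof of Corollary 4.** By [GMT, Proposition 1.2], there is a finite nonempty set $S$ with
$$d_R(X\|U_S)+d_R(U_S\|X)=O(k),\qquad|S-S|\le e^{O(k)}|S|.$$
Plünnecke's inequality gives $|S+S|\le e^{O(k)}|S|$. Apply Theorem 1 to $S$ to obtain $P$, of rank $r=O(k)$.

The set $P-P$ is covered by $2^r$ translates of $P$, so
$$|P-S|\le e^{O(k)}|P|\le e^{O(k\log k)}|S|.$$
Hence $d_R(U_P\|U_S)=O(k)$ and $d_R(U_S\|U_P)=O(k\log k)$. The triangle inequality for $d_R$ [MK, Theorem 1] finishes the proof. ∎

The following examples show that the bounds are optimal up to the implied constants.

**Number of translates.** Let $A$ be the standard basis of $\mathbb Z^d$, with $K=d$. A progression of rank $r$ contains at most $r+1$ points of $A$. With rank $O(\log K)$, we therefore need $K^{1-o(1)}$ translates.

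**Rank.** Let $A=\{1,\dots,N\}^d\subset\mathbb Z^d$, with $K=2^d$. A progression of rank less than $d$ contains at most $|A|/N$ points of $A$. Letting $N\to\infty$ shows that rank at least $\log_2K$ is needed.

**Volume.** Lovett and Regev [LR] prove the following. For every $C$ there is $\alpha>0$ such that, for all large $d$, some intersection $A$ of a lattice with a ball in $\mathbb R^d$ has this property: every progression of rank at most $Cd$ and size at most $|A|$ contains at most $d^{-\alpha d}|A|$ points of $A$. Here one may take $K=5^d$.

By repeated bisection, a progression of volume $\lambda|A|$, with $\lambda\ge1$, is a union of at most $3\lambda$ progressions of the same rank and of volume at most $|A|$. If its rank is at most $Cd$ and $K^{O(1)}$ of its translates cover $A$, then $\lambda\ge d^{\alpha d}K^{-O(1)}$. For large $d$ this is at least $K^{\alpha'\log\log K}$, where $\alpha'>0$ depends only on $C$.

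**Dependence on the exponent.** Let $p$ be a large prime and $N=\lfloor\sqrt p\rfloor$. Take $A=\{1,\dots,N\}^d\subset\mathbb F_p^d$, with $K=2^d$. A subspace of size at most $|A|$ has dimension at most $d/2$, so each of its cosets contains at most $N^{d/2}$ points of $A$. Hence at least $N^{d/2}=K^{\Omega(\log p)}$ cosets are needed.
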